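\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\A}{\mathcal A}
\newcommand{\eps}{\varepsilon}
\newcommand{\rea}{\operatorname{Re}}
\newcommand{\ima}{\operatorname{Im}}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Disjoint unions of balls]{Disjoint unions of balls that are not polynomially convex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is shown that $\C^n$, $n\geq 2$, contains $24$ pairwise disjoint congruent closed balls whose union is not polynomially convex. Thus Kallin's theorem of 1964 on three balls does not extend to finite unions. No amount of separation restores polynomial convexity: every compact set lies in the hull of finitely many congruent balls that are arbitrarily far apart relative to their radius, and the balls can even be replaced by flat totally real disks. This leads to rationally convex embeddings of compact manifolds with large polynomial hulls. None of these hulls can be detected by an attached holomorphic curve. They are found instead through families of curves, each of which has part of its boundary in a region that is removed afterwards by the maximum principle.
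\end{abstract}
\maketitle

\section{Introduction}

Polynomially convex sets are often built by assembling simple pieces, and one then has to know that the union of the pieces is still polynomially convex. For instance, in their work on polynomially convex embeddings of closed manifolds, Gupta and Shafikov \cite{GS21} place models of the CR-singular curves in disjoint balls, and use the fact that sufficiently small balls with given centers have a polynomially convex union \cite[Lemma~5.1]{GS21}. Whether the balls have to be small is a classical question that goes back to Kallin \cite{Ka65}: {\em is every finite union of pairwise disjoint closed balls in $\C^n$ polynomially convex?}

\subsection*{Main result}
We show that the answer is negative for all $n\geq 2$. Let $V_{24}\subset\C^2$ consist of the $24$ points
\[
(\pm1,0),\quad(\pm i,0),\quad(0,\pm1),\quad(0,\pm i),\quad
\Big(\frac{\pm1\pm i}{2},\frac{\pm1\pm i}{2}\Big),
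\]
with all choices of signs. These are the vertices of the regular $24$-cell. Their mutual distances are at least $1$, with equality along the $96$ edges. We regard $\C^2$ as the subspace $\C^2\times\{0\}$ of $\C^n$.

\begin{theorem}\label{t.main}
Let $n\geq 2$. There is an $r<1/2$ such that the union $K$ of the $24$ pairwise disjoint closed balls in $\C^n$ of radius $r$ centered at the points of $V_{24}$ is not polynomially convex. In fact, $\widehat K$ contains a neighborhood of the midpoint of every edge of the $24$-cell.
\end{theorem}

Here the polynomial hull of a compact set $K\subset\C^n$ is
\[
\widehat K=\{z\in\C^n:|P(z)|\leq \|P\|_K\ \text{for all holomorphic polynomials}\ P\},
\]
where $\|P\|_K=\max_K|P|$, and $K$ is polynomially convex if $\widehat K=K$. It is rationally convex if each point outside $K$ is a zero of a polynomial that has no zeros on $K$.

Kallin \cite{Ka65} proved that the union of three disjoint closed balls is polynomially convex. She also showed that the union of three disjoint polydisks need not be; see \cite{Ro89} for further examples. Khudaiberganov \cite{Kh87} proved polynomial convexity for any number of disjoint balls with centers in $\R^n$. Nemirovski \cite{Ne08} proved that every finite union of disjoint closed balls is rationally convex. To our knowledge, the general question had remained open. Kallin's polydisks fail to be polynomially convex because a holomorphic curve joins them. For balls, Nemirovski's theorem rules this out: every holomorphic curve attached to a disjoint union of balls stays in one of them (see Lemma~\ref{l.curves}).

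The balls in Theorem~\ref{t.main} almost touch. Our second result shows that, with more balls, this is unnecessary, and that the hull can contain any prescribed set. By a {\em flat disk} with center $a$ and radius $r$ we mean a set $\{a+Ux:x\in\R^n,\ |x|\leq r\}$, where $U$ is unitary.

\begin{theorem}\label{t.sparse}
Let $n\geq2$, let $X\subset\C^n$ be compact, let $\Omega$ be a neighborhood of $X$, and let $\kappa>2$. Then there are arbitrarily small $r>0$ for which one can find flat disks $D_1,\dots,D_N$ of radius $r$, with centers $a_1,\dots,a_N$, such that
\begin{enumerate}
\item $|a_j-a_k|>\kappa r$ whenever $j\neq k$,
\item the closed balls of radius $r$ centered at $a_1,\dots,a_N$ lie in $\Omega$, and
\item the polynomial hull of $D_1\cup\dots\cup D_N$, and hence that of the union of these balls, contains $X$.
\end{enumerate}
\end{theorem}

In particular, the radii in \cite[Lemma~5.1]{GS21} cannot be chosen in terms of the least distance between the centers alone, even if the sets placed in the balls are totally real disks. Theorem~\ref{t.sparse} also settles the analogous question for translates of an arbitrary convex set.

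\begin{cor}\label{c.convex}
Let $Q\subset\C^n$ be compact and convex. All finite unions of pairwise disjoint translates of $Q$ are polynomially convex if and only if $Q$ contains no nonempty open subset of a two-dimensional complex affine subspace.
\end{cor}

\subsection*{Idea of the proof}
We begin with the open balls of radius exactly $1/2$, whose closures touch at the midpoints of the edges. Suppose three of them touch pairwise, and the plane of their centers has K\"ahler angle less than $\pi/3$. Then an explicit quadratic map gives a holomorphic triangle with its sides in the three balls and its corners at the points of contact. The triangle can be perturbed with its corners fixed, so the hull contains an open cone at each corner.

The real hyperplane between two touching balls is divided into two halves by their common complex tangent hyperplane, and each cone points into one half. If there are cones in both halves, then a piece of a complex parabola joins them across the point of contact, and puts this point in the {\em interior} of the hull. In the $24$-cell this happens at every point of contact. Interior points of a hull are irrelevant to the maximum of a polynomial. So the points of contact can be discarded, and the balls can be shrunk without losing the hull.

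For Theorem~\ref{t.sparse} the region to be discarded is a large ball $B$. If a complex tangent hyperplane at $x\in\partial B$ crosses a suitably oriented flat disk near $x$, then there is a holomorphic annulus through $x$ with one boundary circle in that disk and the other inside $B$. A random sparse family of disks supplies such an annulus for every $x\in\partial B$.

The idea of producing a hull from curves whose boundaries rest partly on the hull itself is due to Stolzenberg. He found two disjoint totally real disks in $\C^2$ whose union is rationally convex but not polynomially convex; see \cite{St66} and the account in \cite{St07}.

\subsection*{Scope for further improvements}
We do not determine the least number of balls in a counterexample. It lies between $4$ and $24$, and the case of four balls remains open. Our criterion (Proposition~\ref{p.crit}) cannot apply to four balls, because the symplectic areas of the coherently oriented faces of a tetrahedron add up to zero. On the other hand, it uses only congruent balls and quadratic triangles, and we have no reason to think that $24$ is optimal.

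\subsection*{Embeddings with large hulls and no attached curves}
Gupta and Shafikov also construct embeddings whose polynomial and rational hulls agree, are nontrivial, and contain no analytic disk \cite[Theorem~1.2]{GS21}. Theorem~\ref{t.sparse} gives embeddings with the opposite behavior.

\begin{theorem}\label{t.emb}
Let $M$ be a compact smooth manifold of dimension $m\geq2$, with or without boundary, that embeds smoothly in $\R^n$. Then there is a smooth totally real embedding of $M$ into $\C^n$ whose image $\Sigma$ has the following properties:
\begin{enumerate}
\item $\Sigma$ is rationally convex,
\item no nonconstant holomorphic curve is attached to $\Sigma$, and
\item $\widehat\Sigma$ contains a nonempty open subset of $\C^m\times\{0\}$.
\end{enumerate}
\end{theorem}

For $m=n$, the proof gives a Lagrangian disk whose polynomial hull has interior points. A totally real disk in $\C^2$ that is rationally but not polynomially convex was found earlier by Duval and Sibony \cite{DS95}.

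\subsection*{Structure of the paper}
Section~\ref{s.hull} contains two elementary facts about hulls. In Section~\ref{s.geom} we isolate the property of the $24$-cell that is needed. The triangles, parabolas and annuli are constructed in Section~\ref{s.curves}. The results above are proved in Section~\ref{s.proofs}.

\section{Function-theoretic preliminaries}\label{s.hull}

\subsection{Notation}
We write $\ip zw=\sum z_j\overline{w_j}$, and $B(a,r)$ for the open ball with center $a$ and radius $r$. Orthogonality always refers to the Hermitian product. A {\em holomorphic curve} is a continuous map $g:S\to\C^n$ from a compact connected Riemann surface with nonempty boundary that is holomorphic in the interior. It is {\em attached} to a compact set $K$ if $g(\partial S)\subset K$. In that case $g(S)\subset\widehat K$, by the maximum principle.

\subsection{Removing part of a set without changing its hull}
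Theorems~\ref{t.main} and~\ref{t.sparse} both rely on the following form of the maximum principle.

\begin{lemma}\label{l.remove}
Let $K,Y\subset\C^n$ be nonempty compact sets. Suppose that for each $y\in Y$ there is a compact set $C_y\subset\intr\widehat{K\cup Y}$ with $y\in\widehat{K\cup C_y}$. Then $Y\subset\widehat K$.
\end{lemma}

\begin{proof}
Otherwise there is a polynomial $P$, necessarily nonconstant, with $\|P\|_Y>\|P\|_K$. Choose $y\in Y$ with $|P(y)|=\|P\|_Y$. Then $|P|\leq|P(y)|$ on $\widehat{K\cup Y}$. Since $P$ is an open map, the inequality is strict on the interior of this set. Hence $\|P\|_{K\cup C_y}<|P(y)|$, which contradicts the choice of $C_y$.
\end{proof}

\subsection{Attached curves}
The next lemma is well known; compare \cite{St63}.

\begin{lemma}\label{l.curves}
Let $K$ be a rationally convex compact set on which every continuous function without zeros has a continuous logarithm. Then every holomorphic curve attached to $K$ has its image in $K$.
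\end{lemma}

\begin{proof}
Let $g:S\to\C^n$ be attached to $K$, and let $x\notin K$. Choose a polynomial $P$ that vanishes at $x$ and has no zeros on $K$. Then $P\circ g$ has a continuous logarithm on $\partial S$. By the argument principle it has no zeros on $S$, so $x\notin g(S)$.
\end{proof}

\section{Geometric preliminaries}\label{s.geom}

\subsection{Equilateral triangles}
For an ordered triple of points in $\C^n$, set
\[
\A(c_0,c_1,c_2)=\ima\big(\ip{c_1}{c_0}+\ip{c_2}{c_1}+\ip{c_0}{c_2}\big).
\]
This is twice the symplectic area of the oriented triangle with these vertices. It is unchanged by cyclic permutations, translations and unitary maps.

\begin{definition}
The triple $(c_0,c_1,c_2)$ is {\em positive} if its three mutual distances equal $1$ and $\A(c_0,c_1,c_2)>\sqrt3/4$.
\end{definition}

The inequality says that the oriented plane of the triangle has K\"ahler angle less than $\pi/3$. We use it in the following form, where $\omega=e^{2\pi i/3}$.

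\begin{lemma}\label{l.normal}
If $(c_0,c_1,c_2)$ is positive, then there are $o,u,v\in\C^n$ such that
\[
c_k=o+\omega^ku+\omega^{2k}v,\qquad k=0,1,2,
\]
and
\begin{equation}\label{e.uv}
\ip uv=0,\qquad |u|^2+|v|^2=\tfrac13,\qquad |u|^2>3|v|^2.
\end{equation}
\end{lemma}

\begin{proof}
Take $o=\frac13\sum c_k$, $u=\frac13\sum\omega^{-k}c_k$ and $v=\frac13\sum\omega^{k}c_k$. Each vertex of an equilateral triangle of side $1$ is at distance $1/\sqrt3$ from the centroid, so
\[
|u|^2+|v|^2+2\rea\big(\omega^{-k}\ip uv\big)=\tfrac13,\qquad k=0,1,2.
\]
This gives the first two relations. After translating so that $o=0$, we get $\ip{c_{k+1}}{c_k}=\omega|u|^2+\omega^2|v|^2$, with indices modulo $3$. Therefore
\[
\A(c_0,c_1,c_2)=\tfrac{3\sqrt3}{2}\big(|u|^2-|v|^2\big).
\]
Positivity now reads $|u|^2-|v|^2>\frac16=\frac12(|u|^2+|v|^2)$, which is the third relation.
\end{proof}

\subsection{The \texorpdfstring{$24$}{24}-cell}

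\begin{definition}
Let $V\subset\C^n$ be a finite set in which the least distance between distinct points is $1$. We call $V$ {\em two-sided} if for every {\em ordered} pair $(a,b)$ of points of $V$ with $|a-b|=1$ there is a $c\in V$ such that $(c,a,b)$ is positive.
\end{definition}

Thus every edge must be traversed by positive triangles in both of its directions.

\begin{lemma}\label{l.24}
The set $V_{24}$ is two-sided.
\end{lemma}

\begin{proof}
Identify a point $(z,w)$ of the unit sphere in $\C^2$ with the matrix
\[
\begin{pmatrix}z&-\overline w\\ w&\overline z\end{pmatrix}\in\operatorname{SU}(2).
\]
Then $V_{24}$ becomes the binary tetrahedral group, that is, the group of units of the Hurwitz quaternions. Acting on first columns, these matrices permute $V_{24}$ transitively by unitary maps of $\C^2$. So it suffices to consider $a=(1,0)$.

For $b=(\alpha,\beta)\in V_{24}\setminus\{a\}$ we have $|a-b|^2=2-2\rea\alpha\geq1$. Equality holds exactly when $\alpha=(1\pm i)/2$, and then $\beta=(\pm1\pm i)/2$. In this case let $c=(\alpha,i\beta)\in V_{24}$. Then $|c-a|=1$ and $|c-b|=\sqrt2\,|\beta|=1$. Moreover,
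\[
\A(c,a,b)=\ima\big(\overline\alpha+\alpha+|\alpha|^2+i|\beta|^2\big)=\tfrac12>\tfrac{\sqrt3}{4}.\qedhere
\]
\end{proof}

\section{Three families of holomorphic curves}\label{s.curves}

\subsection{Triangles between three touching balls}

\begin{lemma}\label{l.triangle}
Let $(c_0,c_1,c_2)$ be positive, and let $p=(c_1+c_2)/2$. There are a compact set $E\subset\C^n$, a vector $e\in\C^n$ and an $\eps>0$ such that
\begin{enumerate}
\item[$(i)$] each point of $E$ either lies in one of the open balls $B(c_k,\frac12)$ or is the midpoint of a side of the triangle,
\item[$(ii)$] $\ip e{c_2-c_1}=i$, and
\item[$(iii)$] $B(p+te,\eps t)\subset\widehat E$ for all sufficiently small $t>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
With $o,u,v$ as in Lemma~\ref{l.normal}, let
\[
f(\zeta)=o-\tfrac12\big(\zeta u+\zeta^2v\big).
\]
Then $f(\omega^k)=o-\frac12(c_k-o)$ is the midpoint of the side opposite to $c_k$. In particular, $f(1)=p$. The unit circle is the union of the arcs $\omega^kI$, $k=0,1,2$, where
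\[
I=\{e^{i\theta}:2\pi/3\leq\theta\leq4\pi/3\}.
\]
For $\zeta=e^{i\theta}$, the first two relations in \eqref{e.uv} give
\begin{align*}
|f(\omega^k\zeta)-c_k|^2
&=\big|1+\tfrac12\zeta\big|^2|u|^2+\big|1+\tfrac12\zeta^2\big|^2|v|^2\\
&=\tfrac14+\big(\cos\theta+\tfrac12\big)|u|^2+\big(\cos2\theta+\tfrac12\big)|v|^2\\
&=\tfrac14+\big(\cos\theta+\tfrac12\big)\big(|u|^2+(2\cos\theta-1)|v|^2\big).
\end{align*}
The last factor is at least $|u|^2-3|v|^2>0$. On $I$ we have $\cos\theta+\frac12\leq0$, and both $\cos\theta+\frac12$ and $1-\zeta^3$ vanish only at the endpoints, where they have simple zeros. Hence there is a $\mu>0$ such that
\begin{equation}\label{e.margin}
|f(\zeta)-c_k|\leq\tfrac12-2\mu\,|1-\zeta^3|,\qquad \zeta\in\omega^kI,\quad k=0,1,2.
\end{equation}

For $\xi\in\C^n$ let $f_\xi(\zeta)=f(\zeta)+(1-\zeta^3)\xi$, and set
\[
E=\{f_\xi(\zeta):|\zeta|=1,\ |\xi|\leq\mu\}.
\]
This set is compact, and it satisfies $(i)$ by \eqref{e.margin}. The disks $f_\xi$ with $|\xi|\leq\mu$ are attached to $E$. So for $0<t<1$ the hull $\widehat E$ contains the ball with center $f(1-t)$ and radius $\mu(1-(1-t)^3)$. The center equals $p-tf'(1)+O(t^2)$, and the radius equals $3\mu t+O(t^2)$. Thus
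\[
B\big(p-tf'(1),\mu t\big)\subset\widehat E\qquad\text{for all small}\ t>0.
\]
Finally, $-f'(1)=\frac12(u+2v)$ and $c_2-c_1=-i\sqrt3\,(u-v)$, so
\[
\ip{-f'(1)}{c_2-c_1}=i\lambda,\qquad\text{where}\ \lambda=\tfrac{\sqrt3}{2}\big(|u|^2-2|v|^2\big)>0.
\]
We obtain $(ii)$ and $(iii)$ with $e=-f'(1)/\lambda$ and $\eps=\mu/\lambda$.
\end{proof}

\subsection{Parabolas through a point of contact}
In the next lemma, the vectors $e_+$ and $e_-$ need not lie in a common complex line.

\begin{lemma}\label{l.parabola}
Let $|a-b|=1$ and $p=(a+b)/2$. Let $E\subset\C^n$ be compact. Suppose there are vectors $e_+,e_-$ and an $\eps>0$ such that $\ip{e_\pm}{b-a}=\pm i$ and
\[
B(p+te_\pm,\eps t)\subset\widehat E\qquad\text{for all small}\ t>0.
\]
Then $p\in\intr\widehat{E\cup F}$ for some compact set $F\subset B(a,\frac12)\cup B(b,\frac12)$.
\end{lemma}

\begin{proof}
Let $W=B(a,\frac12)\cup B(b,\frac12)$. Expanding $|y\pm\frac12(b-a)|^2$, we see that
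\begin{equation}\label{e.W}
p+y\in W\quad\Longleftrightarrow\quad |y|^2<\big|\rea\ip y{b-a}\big|.
\end{equation}
Consider the map
\[
q(\zeta)=\tfrac12\zeta\,(e_+-e_-)+\tfrac12\zeta^2(e_++e_-).
\]
It satisfies $q(0)=0$, $q(\pm1)=e_\pm$ and $\ip{q(\zeta)}{b-a}=i\zeta$. Choose $h>0$ so small that $|q-e_\pm|<\eps$ on the sides $\rea\zeta=\pm1$ of the rectangle
\[
R=\{\zeta\in\C:|\rea\zeta|\leq1,\ |\ima\zeta|\leq h\}.
\]
Now fix a small $t>0$, and let $g=p+tq$. The map $g$ sends the vertical sides of $R$ into $B(p+te_\pm,\eps t)\subset\intr\widehat E$. On the horizontal sides, $|\rea\ip{tq}{b-a}|=th$, while $|tq|^2\leq t^2\max_R|q|^2<th$ if $t$ is small enough. By \eqref{e.W}, $g$ sends these sides into $W$.

Thus $g(\partial R)$ is a compact subset of the open set $W\cup\intr\widehat E$. Choose $\eta>0$ such that the closed $\eta$-neighborhood $G$ of $g(\partial R)$ also lies in this open set. Then $F=G\setminus\intr\widehat E$ is a compact subset of $W$, and $G\subset\widehat{E\cup F}$. For $|y|\leq\eta$ the map $g+y$ sends $\partial R$ into $G$. By the maximum principle on $R$, we get $p+y=g(0)+y\in\widehat G\subset\widehat{E\cup F}$.
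\end{proof}

\subsection{Annuli between a flat disk and a large ball}
A {\em conjugation} of $\C^n$ is a conjugate-linear isometric involution $\sigma$. Its fixed set is a unitary image of $\R^n$, so
\[
D(a,\sigma)=\{a+y:\sigma y=y,\ |y|\leq1\}
\]
is a flat disk of radius $1$. From now on, $\delta=1/20$.

\begin{lemma}\label{l.annulus}
Let $t\geq1$ and $\rho\geq10^4t^3$. Let $\nu$ and $e$ be orthogonal unit vectors, and let $x=\rho\nu$. Suppose that the point $a$ and the conjugation $\sigma$ satisfy
\[
|a-(x-te)|\leq\delta\qquad\text{and}\qquad|\sigma e-\nu|\leq\delta.
\]
Then there is a compact set $C\subset B(0,\rho)$ such that $x$ lies in the polynomial hull of $D(a,\sigma)\cup C$.
\end{lemma}

\begin{proof}
Let $s=1/(8t)$, let $H=\nu^\perp$, and let $\Pi$ be the fixed set of $\sigma$. We first solve a linear equation. Define real-linear maps $L:H\times\Pi\to\C^n$ and $L':\C^n\to H\times\Pi$ by
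\[
L(h,w)=h+s^2\sigma h+w,\qquad
L'(y'+\lambda\nu)=\big(y'-\overline\lambda e,\ \overline\lambda e+\lambda\sigma e\big),
\]
where $y'\in H$ and $\lambda\in\C$. For $y=y'+\lambda\nu$, both components of $L'y$ have norm at most $2|y|$, and
\[
|LL'y-y|=\big|\lambda(\sigma e-\nu)+s^2\sigma(y'-\overline\lambda e)\big|
\leq\big(\tfrac1{20}+\tfrac1{32}\big)|y|\leq\tfrac1{10}|y|.
\]
So $LL'$ is invertible, and every $y$ can be written as $L(h,w)$ with $|h|,|w|\leq3|y|$. We apply this to
\[
y=x-te-a-s^2t\,\sigma e,\qquad |y|\leq\tfrac1{20}+\tfrac1{64}\leq\tfrac1{15}.
\]
With $u=te+h\in H$, we obtain
\[
x=a+w+u+s^2\sigma u,\qquad |h|,|w|\leq\tfrac15,\qquad |u|\leq\tfrac65t.
\]

Now consider the holomorphic annulus
\[
g(\zeta)=a+w+\zeta u+s^2\zeta^{-1}\sigma u,\qquad s\leq|\zeta|\leq2.
\]
It passes through $g(1)=x$. If $|\zeta|=s$, then $s^2\zeta^{-1}=\overline\zeta$, so $g(\zeta)-a=w+\zeta u+\sigma(\zeta u)$. This vector lies in $\Pi$ and has norm at most $\frac15+2s|u|\leq\frac12$. Hence the inner boundary circle lies in $D(a,\sigma)$.

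For the outer circle, put $\gamma=\ip{\sigma u}\nu$. Then $|\gamma|\leq\frac65t$ and $|\gamma-t|\leq\delta t+\frac15\leq\frac14t$. For $|\zeta|=2$ it follows that
\[
\rea\big((\zeta^{-1}-1)\gamma\big)\leq\tfrac35t-\tfrac34t=-\tfrac3{20}t.
\]
Also, $g(\zeta)-x=(\zeta-1)u+s^2(\zeta^{-1}-1)\sigma u$ has norm at most $4t$. Since $\ip ux=0$,
\begin{align*}
|g(\zeta)|^2-\rho^2&=2\rho s^2\rea\big((\zeta^{-1}-1)\gamma\big)+|g(\zeta)-x|^2\\
&\leq-\frac{3\rho}{640\,t}+16t^2<0.
\end{align*}
We may therefore take $C=\{g(\zeta):|\zeta|=2\}$.
\end{proof}

\section{Proofs of the main results}\label{s.proofs}

\subsection{Proof of Theorem~\ref{t.main}}
By Lemma~\ref{l.24}, the theorem is a special case of the following criterion.

\begin{prop}\label{p.crit}
Let $V\subset\C^n$ be two-sided, and let $T$ be the set of midpoints of pairs of points of $V$ at distance $1$. For all $r<1/2$ sufficiently close to $1/2$, the polynomial hull of
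\[
K_r=\bigcup_{a\in V}\overline{B(a,r)}
\]
contains a neighborhood of $T$. In particular, $K_r$ is not polynomially convex.
\end{prop}

\begin{proof}
Let $W=\bigcup_{a\in V}B(a,\frac12)$. For each ordered pair $(a,b)$ in $V$ with $|a-b|=1$, choose $c\in V$ such that $(c,a,b)$ is positive. Lemma~\ref{l.triangle} gives a compact set $E_{ab}\subset W\cup T$ and a vector $e_{ab}$. Let $E$ be the union of the sets $E_{ab}$.

Let $p=(a+b)/2\in T$. We have $\ip{e_{ab}}{b-a}=i$ and $\ip{e_{ba}}{b-a}=-i$. So Lemma~\ref{l.parabola} applies with $e_+=e_{ab}$ and $e_-=e_{ba}$, and gives a compact set $F_p\subset W$ with $p\in\intr\widehat{E\cup F_p}$. The compact set $Z=E\cup\bigcup_{p\in T}F_p$ then satisfies
\[
Z\subset W\cup T\qquad\text{and}\qquad T\subset\intr\widehat Z.
\]

Choose a compact neighborhood $Y$ of $T$ inside $\intr\widehat Z$. The set $Z\setminus\intr Y$ is a compact subset of $W$, so it lies in $K_r$ for all $r<1/2$ close enough to $1/2$. For such $r$ we have $Z\subset K_r\cup Y$, and hence $Y\subset\intr\widehat{K_r\cup Y}$. Lemma~\ref{l.remove}, with $C_y=\{y\}$, gives $Y\subset\widehat{K_r}$.

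Finally, a point of $T$ lies on the boundary of one of the pairwise disjoint open balls that make up $W$. It is therefore not in $W$, and so not in $K_r$.
\end{proof}

\subsection{Proof of Theorem~\ref{t.sparse}}
Cover $X$ by finitely many closed balls of a common radius $R$, such that the concentric balls of radius $2R$ lie in $\Omega$. For a large integer $m$, put
\[
\rho=10^4(3\kappa m)^3\qquad\text{and}\qquad r=R/\rho.
\]
After a dilation by the factor $1/r$, the covering balls have radius $\rho$, and we are looking for flat disks of radius $1$. We choose them at random.

Fix a lattice $\Lambda\subset\C^n$ such that every point of $\C^n$ is within $\delta/4$ of $\Lambda$. The conjugations form a compact set, so we can fix a finite set $\mathcal S$ of them such that every conjugation is within $\delta/2$ of $\mathcal S$ in operator norm. Mark each element of $\Lambda\times\mathcal S$ independently with probability $1/2$. Call $(a,\sigma)$ {\em isolated} if it is marked and no other element $(a',\sigma')$ with $|a'-a|\leq\kappa$ is marked. Then
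\begin{itemize}
\item[$(a)$] distinct isolated elements $(a,\sigma)$ and $(a',\sigma')$ satisfy $|a-a'|>\kappa$;
\item[$(b)$] each element is isolated with the same probability $\pi_0>0$, which does not depend on $m$;
\item[$(c)$] for elements whose points $a$ are more than $2\kappa$ apart from each other, the events of being isolated are independent.
\end{itemize}

On the boundary sphere of each covering ball, choose a finite set that comes within $\delta/4$ of every point of that sphere. This can be done with $O(\rho^{2n})$ points in total. Let $x_0$ be one of these points, and let $\nu_0$ be the outer unit normal of its sphere at $x_0$. Since $n\geq2$, there is a unit vector $e_0$ orthogonal to $\nu_0$. There is also a conjugation that interchanges $e_0$ and $\nu_0$: in suitable unitary coordinates it is $z\mapsto(\overline z_2,\overline z_1,\overline z_3,\dots,\overline z_n)$. Choose $\sigma\in\mathcal S$ and $a_1,\dots,a_m\in\Lambda$ with
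\[
|\sigma e_0-\nu_0|\leq\delta/2,\qquad |a_j-(x_0-t_je_0)|\leq\delta/4,\qquad\text{where}\ t_j=3\kappa j.
\]
We call $(a_1,\sigma),\dots,(a_m,\sigma)$ the {\em candidates} of $x_0$. By $(b)$ and $(c)$, the probability that none of them is isolated is $(1-\pi_0)^m$. Since $\rho^{2n}(1-\pi_0)^m\to0$ as $m\to\infty$, for each large $m$ there is a marking in which every $x_0$ has an isolated candidate. Fix such a marking.

Let $K$ be the union of the disks $D(a,\sigma)$ over all isolated candidates. Part (1) of the theorem follows from $(a)$. Part (2) holds because each center is within $3\kappa m+1$ of a covering ball, and $3\kappa m+2<\rho$.

To prove (3), consider one of the covering balls, and translate it to $\overline{B(0,\rho)}$. Let $x=\rho\nu$ be a point of its boundary. Choose $x_0$ on this sphere with $|x-x_0|\leq\delta/4$, and an isolated candidate $(a_j,\sigma)$ of $x_0$. Let $e$ be the normalized orthogonal projection of $e_0$ to $\nu^\perp$. Then
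\[
|e-e_0|\leq2|\nu-\nu_0|\leq\frac{\delta}{2\rho},
\]
and consequently
\[
|a_j-(x-t_je)|\leq\frac\delta4+\frac\delta4+\frac{t_j\delta}{2\rho}\leq\delta,
\qquad
|\sigma e-\nu|\leq\frac\delta2+\frac\delta\rho\leq\delta.
\]
By Lemma~\ref{l.annulus}, $x\in\widehat{K\cup C_x}$ for some compact set $C_x\subset B(0,\rho)$. For $x\in B(0,\rho)$ the same holds with $C_x=\{x\}$. Lemma~\ref{l.remove}, with $Y=\overline{B(0,\rho)}$, shows that this ball lies in $\widehat K$. Thus $\widehat K$ contains all the covering balls, and (3) follows. \qed

\subsection{Proof of Corollary~\ref{c.convex}}
Suppose first that $Q$ contains a nonempty open subset of a two-dimensional complex affine subspace. After a complex affine change of coordinates, $Q$ contains the closed unit ball $X$ of $\C^2\times\{0\}$. Apply Theorem~\ref{t.sparse} to $X$ in $\C^2$, with $\kappa>\diam Q$ and $r<1/\diam Q$. The translates $Q+a_j/r$ are pairwise disjoint, and the hull of their union contains $r^{-1}X$. This set is connected and has diameter greater than $\diam Q$, so it is not contained in the union.

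Now suppose that $Q$ contains no such set. A convex set has interior in its real affine span, so this span contains no two-dimensional complex affine subspace. After a complex affine change of coordinates, $Q\subset\C\times\R^{n-1}$. Let $K$ be a finite union of disjoint translates of $Q$. For $j\geq2$, the image of $K$ under $z_j$ is a finite union of horizontal segments. By Lavrentiev's theorem, $\rea z_j$ and $\ima z_j$ are uniform limits of polynomials on $K$. We use the following criterion, obtained by iterating \cite[Theorem~1.2.16]{St07}. {\em If the components of $\phi:K\to\R^k$ are uniform limits of polynomials, and every fiber of $\phi$ is polynomially convex, then $K$ is polynomially convex.} Each fiber of $(z_2,\dots,z_n)|_K$ is a finite disjoint union of compact convex sets in a complex line. It has connected complement in that line, and is thus polynomially convex. Hence so is $K$. \qed

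\subsection{Proof of Theorem~\ref{t.emb}}
By Theorem~\ref{t.sparse} and a dilation, there are flat disks $D_1,\dots,D_N$ of radius $1$ in $\C^m=\C^m\times\{0\}$, with centers more than $2$ apart, such that the hull of their union contains a ball of $\C^m$. Let $B_1,\dots,B_N$ be the closed unit balls of $\C^n$ with the same centers.

We move these balls by translations and unitary rotations, keeping them disjoint, until every $D_j$ lies in $\R^m\times\{0\}$. To do so, join the $N$-tuple of centers to a tuple of real points by a smooth path of $N$-tuples of distinct points of $\C^m$. First move the centers radially outwards by a large factor. Then follow the path dilated by the same factor. Finally rotate each ball about its center along a path in $\operatorname U(m)$. The motion of each ball is generated by a time-dependent Hamiltonian for the standard symplectic form. Cutting off these Hamiltonians near the moving balls and adding them, we obtain a symplectic diffeomorphism $\Phi$ of $\C^n$ with $\Phi(D_j)\subset\R^m\times\{0\}$ for all $j$.

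Embed $M$ in $\R^n$, and flatten it near an interior point. After a rigid motion of $\R^n$ and a dilation, its image $M'$ contains all the disks $\Phi(D_j)$. Let $\Sigma=\Phi^{-1}(M')$. Then $\Sigma$ contains $D_1,\dots,D_N$, which gives (3).

Choose $\ell>0$ with $M'\subset[-\ell,\ell]^n$, and a smooth Jordan curve $\Gamma\subset\C$ that contains $[-\ell,\ell]$. Then
\[
\Sigma\subset\Delta\subset\mathbf T,\qquad\text{where}\quad
\Delta=\Phi^{-1}\big([-\ell,\ell]^n\big),\quad \mathbf T=\Phi^{-1}(\Gamma^n).
\]
The torus $\mathbf T$ is Lagrangian. In particular, $\mathbf T$ and $\Sigma$ are totally real. We now use two known results. {\em A closed Lagrangian submanifold of $\C^n$ is rationally convex} \cite{DS95}. {\em On a rationally convex compact totally real submanifold, every continuous function is a uniform limit of rational functions with poles off the submanifold} (see \cite[\S6.3]{St07}). Together they imply that every compact subset of $\mathbf T$ is rationally convex, which gives (1).

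Since $\Delta$ is rationally convex and contractible, Lemma~\ref{l.curves} shows that a holomorphic curve attached to $\Sigma$ has its image in $\Delta$. As $\Delta$ lies in a totally real submanifold, the curve is constant. This gives (2). \qed

\begin{thebibliography}{99}

\bibitem{DS95}
J.~Duval and N.~Sibony,
\emph{Polynomial convexity, rational convexity, and currents},
Duke Math. J. \textbf{79} (1995), 487--513.

\bibitem{GS21}
P.~Gupta and R.~Shafikov,
\emph{Polynomially convex embeddings of odd-dimensional closed manifolds},
J. Reine Angew. Math. \textbf{777} (2021), 273--299; arXiv:2009.12526.

\bibitem{Ka65}
E.~Kallin,
\emph{Polynomial convexity: the three spheres problem},
Proc. Conf. Complex Analysis (Minneapolis, 1964), Springer, Berlin, 1965, 301--304.

\bibitem{Kh87}
G.~Khudaiberganov,
\emph{Polynomial and rational convexity of the union of compacta in $\C^n$},
Izv. Vyssh. Uchebn. Zaved. Mat. (1987), no.~2, 70--74.

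\bibitem{Ne08}
S.~Nemirovski,
\emph{Finite unions of balls in $\C^n$ are rationally convex},
Russian Math. Surveys \textbf{63} (2008), 381--382.

\bibitem{Ro89}
J.-P.~Rosay,
\emph{The polynomial hull of non-connected tube domains, and an example of E.~Kallin},
Bull. London Math. Soc. \textbf{21} (1989), 73--78.

\bibitem{St63}
G.~Stolzenberg,
\emph{Polynomially and rationally convex sets},
Acta Math. \textbf{109} (1963), 259--289.

\bibitem{St66}
G.~Stolzenberg,
\emph{On the analytic part of a Runge variety},
Math. Ann. \textbf{164} (1966), 286--290.

\bibitem{St07}
E.~L.~Stout,
\emph{Polynomial Convexity},
Progress in Mathematics 261, Birkh\"auser, Boston, 2007.

\end{thebibliography}
\end{document}
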